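# Maximum Acyclic Subgraph Above Guarantee: The Logarithmic Loss Is Necessary

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how well the *gain* of a maximum acyclic subgraph over the trivial bound $m/2$ can be approximated in polynomial time. Charikar, Makarychev and Makarychev gave an $O(\log n)$-approximation in 2007. We show that this is optimal: under the Gap Exponential Time Hypothesis, no polynomial-time algorithm achieves a factor $o(\log n)$. The same lower bound holds for the excess over the Poljak–Turzík bound
$$\frac m2+\frac{n-1}{4}.$$

We also exclude the factor $(\log n)^{1-\varepsilon}$, assuming only that NP has no quasi-polynomial-time algorithms. Earlier work excluded constant factors by means of the Unique Games Conjecture, which we do not use.

As a consequence we obtain a dichotomy for all non-trivial ordering constraint satisfaction problems: the best factor for the gain is either $\Theta(\log n)$ or larger than $2^{(\log n)^{1-\varepsilon}}$ for every $\varepsilon>0$.

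## 1 Introduction

In **Maximum Acyclic Subgraph** we order the $n$ vertices of a digraph so that as many of its $m$ arcs as possible point forward. Like Max-Cut, it is NP-hard and always has a solution of size $m/2$. The two problems also share a sharper guarantee. Poljak and Turzík [PT86] proved that every connected oriented graph has an acyclic subgraph with at least
$$m/2+(n-1)/4 \tag{1}$$
arcs. For cuts, this is the Edwards–Erdős bound. We call the amount by which the optimum exceeds $m/2$ the *gain*, and the amount by which it exceeds (1) the *excess*.

Crowston, Jones and Mnich [CJM15] asked where tractability ends above such guarantees. They showed that Max-Cut is fixed-parameter tractable in the excess, and their method was then carried over to acyclic subgraphs [CGJ12, MPSS14]. Every ordering constraint satisfaction problem is likewise fixed-parameter tractable above its average value [GIMY12, MMZ15]. These results cover instances whose optimum is close to the guarantee. We address the remaining instances: *if the optimum is far above the guarantee, how much of the difference can be recovered in polynomial time?*

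Charikar, Makarychev and Makarychev [CMM07] recover an $\Omega(1/\log n)$ fraction of the gain. Their algorithm finds a good directed cut, and they showed that directed cuts can lose a factor $\log n$. Guruswami, Manokaran and Raghavendra [GMR08] turned this example into a proof that no constant factor is achievable under the Unique Games Conjecture. This was later extended to all ordering problems [GHMRC11], and a proof of the conjecture has recently been announced [Ope26]. To our knowledge, the range between constant and logarithmic factors has remained open.

### 1.1 Main Results

We show that the algorithm of [CMM07] is optimal. The hypotheses used here are recalled in Section 2.

**Theorem 1.** *Unless Gap-ETH fails, no polynomial-time algorithm approximates the gain of Maximum Acyclic Subgraph within a factor $o(\log n)$. This holds for unweighted connected oriented graphs, and it also holds for the excess.*

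Weaker assumptions give almost the same bound.

**Theorem 2.** *For unweighted connected oriented graphs, neither the gain nor the excess can be approximated in polynomial time*

*(a) within $c\log n/\log\log\log n$, for some constant $c>0$, unless ETH fails;*

*(b) within $(\log n)^{1-\varepsilon}$, for any fixed $\varepsilon>0$, unless $\mathsf{NP}\subseteq\mathsf{QP}$.*

An *ordering CSP* is given by a rational payoff function $P(x_1,\dots,x_h)$ that depends only on the relative order of its distinct real arguments. An instance on $n$ variables is a list of $h$-tuples of distinct variables. Its gain is the largest total payoff of an ordering minus the average total payoff. We call $P$ *pairwise* if
$$P=c_0+\sum_{i<j}c_{ij}\operatorname{sgn}(x_j-x_i).$$

**Theorem 3.** *Let $P$ be non-constant.*

*(a) If $P$ is pairwise, then its gain can be approximated within $O(\log n)$ in polynomial time, and the lower bounds of Theorems 1 and 2 hold for its gain.*

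*(b) Otherwise, for every $\varepsilon>0$, its gain cannot be approximated within $2^{(\log n)^{1-\varepsilon}}$ in polynomial time, unless $\mathsf{NP}\subseteq\mathsf{QP}$.*

For example, Cyclic Ordering falls under (a) and Betweenness under (b).

### 1.2 Our Techniques and Related Work

For Max-Cut, the gain has an $O(\log n)$-approximation [CW04], and Arora et al. [ABHKS05] proved hardness within a small power of $\log n$. Orderings present two different obstacles. First, reversing an ordering negates its gain, so one cannot enforce constraints by heavy penalties. Second, the best ordered partition into two classes can be approximated within a constant factor [AN06]. The hardness must therefore come from logarithmically many scales of the ordering at once.

Our first ingredient is a substitute for unique games, which we call a *linear game*. Its constraints are matrices that preserve lengths on average. We construct linear games with perfect completeness whose soundness is polynomially small in the number of labels. Guruswami et al. [GRSW12] and Briët, Regev and Saket [BRS15] previously avoided unique games in constant-factor hardness proofs for quadratic forms. Leaving most coordinates of a repeated game unchanged is an idea from [FK00, Kho02]. Using unordered tuples to save size is familiar from birthday repetition [AIM14, MR17].

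We combine the game with a multiscale gadget, a variant of those in [CMM07, GMR08]. As in [ABHKS05], the test sees only the degree-one part of a function. This lets us replace the long code by a four-wise independent sample space.

Our second ingredient is the soundness analysis. We view the value of an ordering as a signed area enclosed by a path in Euclidean space. After a few influential labels are discarded, the path is regular enough that its area is bounded by a constant, however many scales there are. The inequality behind this is a discrete version of Young's inequality for Stieltjes integrals [You36].

Theorem 3(b) is a reduction from a result of Håstad and Venkatesh [HV04].

## 2 Preliminaries

An *oriented graph* has no loops, parallel arcs or opposite arcs. It is *connected* if its underlying graph is. We study the following problem.

> **Acyclic Subgraph Above Guarantee**
>
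> *Instance:* A connected oriented graph $G$ with $n$ vertices and $m$ arcs.
>
> *Task:* Estimate the gain $a(G)-m/2$, or the excess $a(G)-m/2-(n-1)/4$, where $a(G)$ is the largest number of arcs in an acyclic subgraph.

To approximate a quantity $g$ within a factor $\rho$ is to output a number in $[g/\rho,g]$. Our lower bounds thus apply also to algorithms that output an ordering.

For a skew-symmetric matrix $W$ and an ordering $\prec$ of its index set, let
$$W(\prec)=\sum_{z\prec z'}W(z,z'),\qquad \operatorname{val}(W)=\max_\prec W(\prec).$$
The gain of $G$ is half the value of its skew adjacency matrix. The algorithm of [CMM07] finds, for any skew-symmetric $W$ of order $n$, an ordering with $W(\prec)=\Omega(\operatorname{val}(W)/\log n)$.

A *formula* is a 3-CNF formula, and $s$ denotes its number of clauses. It is *$\gamma$-unsatisfiable* if every assignment violates at least $\gamma s$ clauses. We use the following assumptions.

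- **Gap-ETH** [Din16, MR17]: for some $\gamma,\eta>0$, satisfiable formulas cannot be distinguished from $\gamma$-unsatisfiable ones in time $O(2^{\eta s})$.
- **ETH**, through its consequence [IPZ01] that satisfiability cannot be decided in time $2^{o(s)}$.
- $\mathsf{NP}\not\subseteq\mathsf{QP}$, where $\mathsf{QP}$ is deterministic quasi-polynomial time.

Dinur's PCP theorem [Din07] provides constants $\gamma,b>0$ and a polynomial-time map from formulas with $s_0$ clauses to formulas with $O(s_0\log^b s_0)$ clauses. It preserves satisfiability and sends unsatisfiable formulas to $\gamma$-unsatisfiable ones.

In the *clause–variable game*, one player receives a random clause and names an assignment satisfying it. The other receives a random variable of that clause and names its value. They win if they agree. By the parallel repetition theorem [Raz98], in the form given in [DS14], the players win $j$ simultaneous independent copies with probability at most
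$$(1-\gamma^2/144)^j \tag{2}$$
when the formula is $\gamma$-unsatisfiable.

We write $e_a$ for standard basis vectors. For a family of vectors $(x_i)$ and an index set $J$, we write $x(J)=\sum_{i\in J}x_i$. Throughout, $s$ is sufficiently large, and implied constants may depend on $\gamma$.

## 3 A Gap Reduction to Maximum Acyclic Subgraph

Theorems 1, 2 and 3(a) all rest on the following lemma, whose proof occupies this section.

**Lemma 4.** *For every $\gamma>0$ there are constants $c,C>0$ and an algorithm with the following property. Given a formula and an integer $t$ with $\ln s\le t\le s$, it computes in time $(2s/t)^{O(t)}$ a rational skew-symmetric matrix $W$, with entries in $[-1,1]$ and zero row sums, such that*

- *$\operatorname{val}(W)\ge ct$ if the formula is satisfiable;*
- *$\operatorname{val}(W)\le C$ if the formula is $\gamma$-unsatisfiable.*

We build the linear game in Lemma 5 and the gadget in Lemma 6. Lemma 7 treats satisfiable formulas. Lemmas 8 and 9 supply the estimates for unsatisfiable ones.

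A *linear game* consists of a finite set $U$ of questions, a finite set $\Lambda$ of labels, and a finitely supported random triple $(u,\omega,S)$. Here $u\in U$, the variable $\omega$ is called the *message*, and $S$ is a real $\Lambda\times\Lambda$ matrix such that
$$\mathbb E[S^{\mathsf T}S\mid u]=I. \tag{3}$$

An *assignment* $f$ gives each question a vector $f_u\in\mathbb R^\Lambda\otimes\mathcal K$, where $\mathcal K$ is any Euclidean space. The matrix $S$ acts on the first factor. Define
$$(Tf)(\omega)=\mathbb E[Sf_u\mid\omega],\qquad \langle Tf,Tg\rangle=\mathbb E_\omega\langle (Tf)(\omega),(Tg)(\omega)\rangle .$$
By Jensen's inequality and (3),
$$\|Tf\|^2\le\mathbb E\|f_u\|^2. \tag{4}$$
An assignment is *simple* if each $f_u$ has the form $e_{a(u)}\otimes c_u$ with $\|c_u\|\le1$. Let $f^{u,a}$ be the assignment, with $\mathcal K=\mathbb R$, that equals $e_a$ at $u$ and zero elsewhere.

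**Lemma 5.** *For every $\gamma>0$ there are $r\in\mathbb N$ and $\beta\in(0,1)$ such that every formula and every $1\le t\le s$ determine a linear game with $|U|\le(2s/t)^{O(t)}$, $|\Lambda|=7^{rt}$, and the following properties.*

*(P1) If the formula is satisfiable, there are labels $a(u)$ such that $Se_{a(u)}$ is a unit vector determined by $\omega$.*

*(P2) If the formula is $\gamma$-unsatisfiable, then $\|Tf\|^2\le e^{-\beta t/4}$ for every simple assignment $f$.*

*(P3) The numbers $\langle Tf^{u,a},Tf^{u',a'}\rangle$ are rational and can be computed in time $(2s/t)^{O(t)}$.*

*Proof.* Choose $r$ with $(1-\gamma^2/144)^r\le1/16$, and let $\Sigma=[7]^r$ and $\beta=7^{-r}$. Number the satisfying assignments of each clause by $1,\dots,7$, with repetitions if necessary. Identify $\{0,1\}^r$ with a subset of $\Sigma$.

**One round.** Choose a tuple $v$ of $r$ independent uniform clauses. Choose a random variable from each, giving a tuple $w$. A label $a\in\Sigma$ assigns values $\pi(a)\in\{0,1\}^r$ to $w$. Let $\Pi$ be the matrix with $\Pi e_a=e_{\pi(a)}$.

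The matrix $B_v=\mathbb E[\Pi^{\mathsf T}\Pi\mid v]$ is positive semidefinite with unit diagonal. Its trace is $1/\beta$, so $0\preceq\beta B_v\preceq I$. We may therefore define
$$A_v=\left(\frac{I-\beta B_v}{1-\beta}\right)^{1/2}.$$
The columns of $A_v$ are unit vectors, and $\|A_v\|^2\le1/(1-\beta)$.

Independently, with probability $\beta$, declare the round *active*. An active round has message $w$ and matrix $\Pi$. An inactive round has message $v$ and matrix $A_v$. The message also records whether the round is active. Since $\beta B_v+(1-\beta)A_v^2=I$, one round is a linear game with question $v$.

**The game.** Play $t$ independent rounds, with matrices $S_1,\dots,S_t$, and let $\omega$ be the list of their messages. Sort the $rt$ chosen clauses, using a permutation $\sigma$ drawn uniformly from those that sort them. The question $u$ is the sorted list, so
$$|U|\le\binom{s+rt}{rt}\le(2s/t)^{O(t)}.$$
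Let $\Lambda=[7]^{rt}$. Let $R_\sigma$ be the permutation matrix that turns a label of the sorted list into the corresponding label of the original list, and put
$$S=(S_1\otimes\dots\otimes S_t)R_\sigma .$$
Conditioned on the original list and on $\sigma$, the expectation of $S^{\mathsf T}S$ is $I$. Hence (3) holds. All columns of $S$ are unit vectors.

**(P1).** Label each clause by the first number that represents the restriction of a fixed satisfying assignment. Then $Se_{a(u)}$ is a tensor product whose $i$th factor is a unit vector determined by the $i$th message.

**(P2).** Let $f_u=e_{a(u)}\otimes c_u$ be simple. Condition on the set of active rounds, and let $j$ be its size. We can write
$$Sf_u=A(e_y\otimes c_u).$$
Here $A$ applies the matrices of the inactive rounds, and $y$ is obtained from $a(u)$ by undoing the sorting and applying $\pi$ in the active rounds. The matrix $A$ is determined by $\omega$, and $\|A\|^2\le(1-\beta)^{-(t-j)}$. Moreover,
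$$\big\|\mathbb E[e_y\otimes c_u\mid\omega]\big\|^2\le\sum_{y_0}\Pr[y=y_0\mid\omega]^2\le\max_{y_0}\Pr[y=y_0\mid\omega].$$

Fix the clauses of the inactive rounds as well. The labels $a(u)$ now give a strategy for the clause player in $rj$ copies of the clause–variable game, with $\sigma$ as private randomness. Let the variable player answer with the active coordinates of the most likely $y_0$. By (2), the maximum above has expectation at most $16^{-j}$.

We also have $\|(Tf)(\omega)\|\le1$, because the columns of $S$ are unit vectors. So the conditional expectation of $\|(Tf)(\omega)\|^2$ is at most
$$\min\{1,(1-\beta)^{-(t-j)}16^{-j}\}\le(1-\beta)^{-(t-j)/2}4^{-j}.$$
Averaging over the set of active rounds gives
$$\|Tf\|^2\le\left(\sqrt{1-\beta}+\beta/4\right)^t\le(1-\beta/4)^t\le e^{-\beta t/4}.$$

**(P3).** For a single unsorted round these inner products are rational and computable in polynomial time, because $A_v$ enters only through $A_v^2$.

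Let $g$ and $g'$ be the numbers of permutations that fix the lists $u$ and $u'$. By independence of the rounds, $gg'\langle Tf^{u,a},Tf^{u',a'}\rangle$ is a sum over pairs of permutations of the $rt$ positions. Each pair arranges the labeled lists $(u,a)$ and $(u',a')$ into $t$ groups of size $r$, and contributes the product of the $t$ corresponding one-round inner products. We evaluate this sum by dynamic programming, one round at a time. The state is the pair of sets of positions already used. This takes time $4^{rt}s^{O(1)}$ per inner product. ∎

We turn to the gadget. Let $X=\mathbb Z_3^d$, ordered lexicographically with $0<1<2$. Let $L^2(X)$ be the space of real functions on $X$ with the uniform probability measure, and let $\mathbf 1_x$ be the indicator of $x$.

**Lemma 6.** *There is an explicit rational skew-symmetric operator $H$ on $L^2(X)$ with $\|H\|\le1$ that annihilates constants and satisfies*
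$$\sum_{x<y}\langle\mathbf 1_x,H\mathbf 1_y\rangle=d/6 .$$

*Proof.* Let $E_j$ be conditional expectation given the first $j$ digits, and let $(\tau_j\phi)(x)=\phi(x+e_j)$. These operators all commute, and $\tau_jE_{j-1}=E_{j-1}$. Put
$$H=\frac12\sum_{j=1}^d(\tau_j-\tau_j^{-1})E_j=\frac12\sum_{j=1}^d(\tau_j-\tau_j^{-1})(E_j-E_{j-1}).$$
The projections $E_j-E_{j-1}$ have mutually orthogonal ranges. On each range, $H$ is skew-symmetric and has norm at most $1$. It vanishes on constants.

The sum $\sum_{x<y}\langle\mathbf 1_x,\tau_j^{\pm1}E_j\mathbf 1_y\rangle$ is the probability that a uniform digit increases when $\pm1$ is added modulo $3$. This is $2/3$ for $+1$ and $1/3$ for $-1$. So each $j$ contributes $1/6$. ∎

**The matrix $W$.** Take the game of Lemma 5, and set
$$d=\lfloor\beta t/40\rfloor,\qquad M=|X|=3^d .$$
Embed $\Lambda$ in the field $\mathbb F$ of order $3^{2rt}$, and fix an $\mathbb F_3$-linear surjection $\mathbb F\to X$. Let $\Phi$ be the set of polynomials of degree at most $3$ over $\mathbb F$. Thus $|\Phi|=3^D$ with $D=8rt$. For $p\in\Phi$ and $a\in\Lambda$, let $p_a\in X$ be the image of $p(a)$. For uniform $p$, the variables $p_a$ are uniform and four-wise independent.

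To each $p$ associate the vector
$$\xi_p=\frac1{|\Phi|}\sum_{a\in\Lambda}e_a\otimes(M\mathbf 1_{p_a}-1)\ \in\ \mathbb R^\Lambda\otimes L^2(X).$$
For $J\subseteq\Phi$ we then have
$$\xi(J)=\sum_a e_a\otimes\phi_{J,a},\qquad \phi_{J,a}(x)=\Pr[p\in J\mid p_a=x]-\Pr[p\in J]. \tag{5}$$
The function $p\mapsto\phi_{J,a}(p_a)$ is the orthogonal projection of $\mathbf 1_J$ onto the mean-zero functions of $p_a$. For different $a$ these spaces are orthogonal, so
$$\|\xi(J)\|^2\le|J|/|\Phi|. \tag{6}$$

The index set of $W$ is $Z=U\times\Phi$, which has size $(2s/t)^{O(t)}$. For $z=(u,p)$, let $F_z$ be the assignment that equals $\xi_p$ at $u$ and zero elsewhere. With $H$ acting on the factor $L^2(X)$, define
$$W(z,z')=\langle TF_z,\,HTF_{z'}\rangle .$$
This matrix is skew-symmetric because $H$ is. Its entries lie in $[-1,1]$ by (4) and (6). Its row sums vanish because $\xi(\Phi)=0$. By (P3), it is rational and can be computed in time $(2s/t)^{O(t)}$.

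**Lemma 7.** *If the formula is satisfiable, then $\operatorname{val}(W)\ge d/6$.*

*Proof.* Take the labels from (P1), and write $\theta(\omega)=Se_{a(u)}$. Partition $Z$ into the classes
$$Z_x=\{(u,p):p_{a(u)}=x\},\qquad x\in X.$$
By (5) and pairwise independence, the assignment $F(Z_x)$ equals $e_{a(u)}\otimes(\mathbf 1_x-1/M)$ at $u$. Hence $TF(Z_x)=\theta\otimes(\mathbf 1_x-1/M)$. The entries of $W$ on $Z_x\times Z_y$ therefore sum to $\langle\mathbf 1_x,H\mathbf 1_y\rangle$.

Order the classes as in $X$. Pairs from different classes contribute $d/6$ by Lemma 6. Within each class, choose an arbitrary ordering or its reverse so that the contribution is non-negative. ∎

We now bound sums over ordered pairs one scale at a time. Let $x=(x_1,\dots,x_{3^L})$ be a sequence in a Euclidean space. A sequence whose length is not a power of $3$ is padded with zeros. For $0\le l\le L$, split the index set into $3^l$ equal intervals, the *blocks of level $l$*. Define
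$$V_l(x)=\Big(\sum_{J\text{ of level }l}\|x(J)\|^2\Big)^{1/2},\qquad N(x)=\sum_{l=0}^L(l+1)V_l(x).$$

**Lemma 8.** *Let $x$ and $y$ be sequences of length $3^L$. Merge them into one list in any way that preserves the order of each. Then*
$$\Big|\sum_{x_i\text{ before }y_j}\langle x_i,y_j\rangle\Big|\le12\,N(x)N(y).$$

*Proof.* Pad the merged list with empty places to length $3^{L+1}$, and split it recursively into thirds. Step $k$, for $k=0,\dots,L$, produces parts of length $3^{L-k}$. Every pair in the sum is separated at exactly one step, and there are three choices for the two thirds that receive its members.

Fix $k$ and one of these choices. The corresponding pairs contribute $\sum_\nu\langle x(I_\nu),y(J_\nu)\rangle$, where the $I_\nu$ are disjoint intervals of length at most $3^{L-k}$, and so are the $J_\nu$.

Partition each $I_\nu$ into its maximal blocks. These have level at least $k$. There are at most four of each level, since their parents contain an endpoint of $I_\nu$ and each parent supplies at most two. The triangle inequality over levels, and Cauchy–Schwarz within a level, give
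$$\Big(\sum_\nu\|x(I_\nu)\|^2\Big)^{1/2}\le2\sum_{l\ge k}V_l(x).$$
The same holds for $y$. By Cauchy–Schwarz, the whole sum has absolute value at most
$$12\sum_{k=0}^L\Big(\sum_{l\ge k}V_l(x)\Big)\Big(\sum_{l\ge k}V_l(y)\Big)\le12N(x)N(y).\qquad∎$$

The next lemma shows that, for the vectors $\xi_p$, only a few labels can keep $V_l$ from decaying.

**Lemma 9.** *For every ordering of $\Phi$ there is a set $\Lambda'$ of at most $(D+1)M^2$ labels with the following property. Let $\xi^0_p$ be obtained from $\xi_p$ by setting its components in $\Lambda'$ to zero. Then the ordered sequence $\xi^0$ satisfies*
$$V_l(\xi^0)\le(3^{1-l}+1/M)^{1/6}\qquad(0\le l\le D).$$

*Proof.* Define the influence of $a$ to be $\sum_J\|\phi_{J,a}\|^2$, where $J$ runs over the blocks of all levels. By (6), the influences sum to at most $D+1$. Let $\Lambda'$ consist of the labels of influence greater than $M^{-2}$, so that $|\Lambda'|\le(D+1)M^2$. For $a\notin\Lambda'$ and every block $J$,
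$$\|\phi_{J,a}\|_\infty^2\le M\|\phi_{J,a}\|^2\le1/M .$$

Fix $l$. For a block $J$ of level $l$, let $g_J(p)=\sum_{a\notin\Lambda'}\phi_{J,a}(p_a)$. This is an orthogonal projection of $\mathbf 1_J$, so
$$\|\xi^0(J)\|^2=\mathbb E g_J^2=\mathbb E[\mathbf 1_Jg_J]\le3^{-l}.$$
The summands of $g_J$ have mean zero and are four-wise independent. Hence
$$\mathbb E g_J^4\le3(\mathbb E g_J^2)^2+\sum_{a\notin\Lambda'}\mathbb E\phi_{J,a}^4\le(3^{1-l}+1/M)\,\mathbb E g_J^2 .$$
Write $V=V_l(\xi^0)$. The blocks of level $l$ partition $\Phi$, so Hölder's inequality gives
$$V^2=\sum_J\mathbb E[\mathbf 1_Jg_J]\le\Big(\sum_J\mathbb E g_J^4\Big)^{1/4}\le\big((3^{1-l}+1/M)V^2\big)^{1/4}.$$
Rearranging proves the claim. ∎

*Proof of Lemma 4.* Since $d=\Theta(t)$, Lemma 7 settles the satisfiable case. Suppose the formula is $\gamma$-unsatisfiable, and fix an ordering $\prec$ of $Z$.

For each $u$, apply Lemma 9 to the ordering induced on $\{u\}\times\Phi$. This gives a set $\Lambda'_u$ and vectors $\xi^0_{u,p}$. For $z=(u,p)$, write $F_z=F_z^0+F_z^1$, where $F_z^1$ keeps the components in $\Lambda'_u$ and $F^0_z$ keeps the others. Then
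$$W(\prec)=\sum_{z\prec z'}\langle TF^1_z,HTF_{z'}\rangle+\sum_{z\prec z'}\langle TF^0_z,HTF^1_{z'}\rangle+\sum_{z\prec z'}\langle TF^0_z,HTF^0_{z'}\rangle. \tag{7}$$

**The first two sums.** Let $(Y_i)$ be any partition of $Z$. By (4) and (6),
$$\sum_i\|TF(Y_i)\|^2\le1,\qquad\sum_i\|TF^0(Y_i)\|^2\le1 .$$
Regard the family $(F^1(Y_i))_i$ as a single assignment $f$, with $\mathcal K=\bigoplus_iL^2(X)$. By (6), each $f_u$ has norm at most $1$. It is supported on $\Lambda'_u$. So $f$ is a sum of at most $(D+1)M^2$ simple assignments. Since $M^2\le e^{\beta t/16}$, property (P2) gives
$$\Big(\sum_i\|TF^1(Y_i)\|^2\Big)^{1/2}=\|Tf\|\le(D+1)M^2e^{-\beta t/8}\le(D+1)e^{-\beta t/16}.$$

These estimates bound every $V_l$ of the sequences $(TF_z)$, $(TF^0_z)$ and $(TF^1_z)$, listed according to $\prec$. Applying $H$ does not increase $V_l$. The number of levels is $O(\log|Z|)=O(t^2)$, because $t\ge\ln s$. By Lemma 8, each of the first two sums in (7) has absolute value $O(t^9e^{-\beta t/16})=O(1)$.

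**The third sum.** Sample $\omega$. Then sample $(u,S)$ and $(u',S')$ independently, conditioned on $\omega$. By the definition of $T$, the third sum equals
$$\mathbb E\sum_{p,p'\,:\,(u,p)\prec(u',p')}\langle S\xi^0_{u,p},\,HS'\xi^0_{u',p'}\rangle .$$
Let $x=(S\xi^0_{u,p})_p$ and $x'=(S'\xi^0_{u',p})_p$, each listed according to $\prec$. The inner sum comes from a merge of $x$ and $Hx'$. When $u=u'$, this merge places each term of $Hx'$ just before the corresponding term of $x$.

The sequences $x$ and $x'$ have the same distribution. By Lemma 8 and Cauchy–Schwarz, the third sum is therefore at most
$$12\,\mathbb E[N(x)N(x')]\le12\,\mathbb E N(x)^2 .$$
The partition of $\Phi$ into blocks depends only on $u$. Hence (3) gives $\mathbb E[V_l(x)^2\mid u]=V_l(\xi^0_u)^2$. By Minkowski's inequality and Lemma 9,
$$\big(\mathbb E N(x)^2\big)^{1/2}\le\sum_{l\ge0}(l+1)3^{(1-l)/6}+(D+1)^2\,3^{-d/6}.$$
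The series converges, and the last term is bounded because $D=O(d)$. Thus $W(\prec)=O(1)$. ∎

## 4 Algorithmic Lower Bounds

We first remove the weights, using the standard pseudorandomness of inner products.

**Lemma 10.** *Given a rational skew-symmetric matrix $W$ of sufficiently large order $n_0$, with entries in $[-1,1]$, one can compute in polynomial time a number $\kappa>0$ and a connected oriented graph on at least $n_0$ vertices whose gain and excess both lie within $2\kappa$ of $\kappa\operatorname{val}(W)$.*

*Proof.* Round $n_0^2W$ to a skew-symmetric integer matrix $W'$. Then $|\operatorname{val}(W')-n_0^2\operatorname{val}(W)|\le n_0^2$. Choose a prime $q$ with $n_0^2<q\le2n_0^2$.

Replace each index $z$ by vertices $(z,\alpha)$, for $\alpha\in\mathbb F_q^{10}$. Whenever $w=W'(z,z')>0$, draw an arc from $(z,\alpha)$ to $(z',\alpha')$ if $\alpha\cdot\alpha'\in\{0,\dots,w-1\}$. This gives an oriented graph.

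By Fourier expansion over $\mathbb F_q$, the matrix of these arcs has entries $w/q+E(\alpha,\alpha')$. Here $E$ is a combination, with coefficients of modulus at most $1$, of the matrices $(e^{2\pi i\theta\,\alpha\cdot\alpha'/q})$ for $\theta\ne0$. Each of them has operator norm $q^5$, so $\|E\|\le q^6$.

Fix an ordering, and count forward arcs minus backward arcs. The terms $w/q$ contribute $q^{19}$ times the average of $W'(\prec)$ over the orderings induced on one random copy of each index. This is at most $q^{19}\operatorname{val}(W')$. Equality is attained by taking an optimal ordering for $W'$ and keeping the copies of each index together.

To bound the contribution of one matrix $E$, apply Lemma 8 in both directions to $x_\alpha=e_\alpha$ and $y_{\alpha'}=Ee_{\alpha'}$. We have $V_l(x)\le q^5$ and $V_l(y)\le q^{11}$, so the contribution is $O(q^{16}\log^4q)$. There are at most $q$ such matrices. The gain is therefore
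$$\tfrac12q^{19}\big(\operatorname{val}(W')+o(1)\big).$$

The graph has at most $q^{11}$ vertices. Joining its components by single arcs, and subtracting $(n-1)/4$, each change this quantity by at most $q^{11}$. Take $\kappa=q^{19}n_0^2/2$. ∎

*Proof of Theorems 1 and 2.* Lemmas 4 and 10 produce a graph whose order $n$ satisfies
$$t\le\log n=O\big(t\log(2s/t)\big).$$
There is a constant $c'>0$ such that approximating its gain or excess within $c't$ distinguishes satisfiable from $\gamma$-unsatisfiable formulas. With a polynomial-time approximation algorithm, the total time is $(2s/t)^{O(t)}$. It remains to choose $t$.

For Theorem 1, suppose a polynomial-time algorithm has factor $o(\log n)$. Let $\gamma,\eta$ be as in Gap-ETH, and take $t=\lceil\lambda s\rceil$. For a small enough constant $\lambda>0$, the total time is $O(2^{\eta s})$. With $\lambda$ fixed we have $\log n=O(t)$, so the factor is below $c't$ for large $s$. This contradicts Gap-ETH.

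For Theorem 2(a), apply Dinur's theorem to a formula with $s_0$ clauses, and take $t=\lceil s/(\ln s)^{b+1}\rceil$. Then $t\log(2s/t)=O(t\log\log t)=o(s_0)$, so the total time is $2^{o(s_0)}$. Also $\log n/\log\log\log n=O(t)$. A small enough constant multiple of this factor is below $c't$.

For Theorem 2(b), apply Dinur's theorem and take $t=\lceil(\ln s)^{1/\varepsilon}\rceil$, where we may assume $\varepsilon<1$. The total time is quasi-polynomial, and $\log n=O(t^{1+\varepsilon})$. Hence $(\log n)^{1-\varepsilon}=o(t)$. ∎

## 5 A Dichotomy for Ordering CSPs Above Average

We now prove Theorem 3. Subtracting a constant, we may assume that $P$ has mean zero. The payoffs of the $h!$ rearrangements of a tuple then sum to zero. So a tuple of weight $-1$ can be simulated by its other $h!-1$ rearrangements, and we may use polynomially bounded integer weights of either sign. Implied constants may now depend on $P$.

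**Lemma 11.** *If $P$ is not pairwise then, after permuting its arguments, there are distinct reals $\alpha_1^\pm,\alpha_2^\pm,\alpha_3^\pm,\alpha_4,\dots,\alpha_h$ such that*
$$\Gamma=\sum_{\epsilon\in\{\pm1\}^3}\epsilon_1\epsilon_2\epsilon_3\,P(\alpha_1^{\epsilon_1},\alpha_2^{\epsilon_2},\alpha_3^{\epsilon_3},\alpha_4,\dots,\alpha_h)>0 .$$

*Proof.* Exchanging $\alpha_1^+$ and $\alpha_1^-$ negates $\Gamma$. So suppose that all these third differences vanish. We show that $P$ is pairwise.

Fix $i<j$, and place all other arguments outside $[0,3]$. Displaying only the arguments $x_i,x_j$, we have
$$P(0,1)-P(0,3)-P(2,1)+P(2,3)=P(2,3)-P(2,1).$$
The right side is the change $\Delta_{ij}$ caused by exchanging $i$ and $j$ when they are adjacent. By assumption, the left side is unchanged when one of the other arguments moves. Moving them one at a time shows that $\Delta_{ij}$ does not depend on their positions.

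Therefore $P-\frac12\sum_{i<j}\Delta_{ij}\operatorname{sgn}(x_j-x_i)$ is invariant under all adjacent exchanges, and so it is constant. ∎

*Proof of Theorem 3.* **(a)** The total payoff of an instance is $W(\prec)$ for an easily computed skew-symmetric matrix $W$. The upper bound follows from [CMM07].

For the lower bounds, assume without loss of generality that $c_{12}\ne0$. Take $W$ from Lemma 4, of order $n_0$, and add variables $y_3,\dots,y_h$. For $z\ne z'$, give the tuple $(z,z',y_3,\dots,y_h)$ weight $n_0^2W(z,z')$.

Every term of $P$ other than the one with coefficient $c_{12}$ depends on at most one of $z,z'$. These terms cancel, because the row and column sums of $W$ vanish. The total payoff is thus $2c_{12}n_0^2W(\prec)$. Reversing $\prec$ changes its sign. After rounding the weights, the gain is therefore
$$n_0^2\big(2|c_{12}|\operatorname{val}(W)+O(1)\big).$$
The three choices of $t$ in Section 4 apply unchanged.

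**(b)** We use the following theorem of Håstad and Venkatesh [HV04]; see also [KN12]. Consider systems of $m$ linear equations over $\mathbb F_2$ in $n$ variables, with three variables in each equation. For every $\varepsilon>0$, the maximum number of satisfied equations minus $m/2$ cannot be approximated within $2^{(\log n)^{1-\varepsilon}}$ in polynomial time, unless $\mathsf{NP}\subseteq\mathsf{QP}$.

This quantity is $\frac12\max f$, for a multilinear cubic form $f$ on $\{\pm1\}^n$. Let $A$ be the symmetric integer trilinear form with $A(x,x,x)=6f(x)$, and let $\|A\|$ be its maximum over three sign vectors. The form $f$ is odd and multilinear, and
$$A(x,y,z)=\mathbb E_\epsilon\big[\epsilon_1\epsilon_2\epsilon_3f(\epsilon_1x+\epsilon_2y+\epsilon_3z)\big].$$
Hence $6\max f\le\|A\|\le27\max f$.

Create variables $(b,i,\epsilon)$ for $b\in[3]$, $i\in[n]$ and $\epsilon=\pm1$, together with $y_4,\dots,y_h$. Give the tuple
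$$\big((1,i,\epsilon_1),(2,j,\epsilon_2),(3,k,\epsilon_3),y_4,\dots,y_h\big)$$
weight $\epsilon_1\epsilon_2\epsilon_3A_{ijk}$. We claim that the gain lies between $\Gamma\|A\|$ and $(\log n)^{O(1)}\|A\|$. Applying the theorem of Håstad and Venkatesh with $\varepsilon/2$ then proves (b).

For the lower estimate, take optimal sign vectors $x^1,x^2,x^3$. Place $(b,i,\epsilon)$ very close to $\alpha_b^{\epsilon x^b_i}$, and place $y_j$ at $\alpha_j$. The total payoff is $\Gamma A(x^1,x^2,x^3)$.

For the upper estimate, fix an ordering and identify the variables with their ranks in $[n']$, where $n'=O(n)$. The sign function on $\{-n',\dots,n'\}$, viewed modulo $2n'+1$, has Fourier coefficients of total modulus $O(\log n)$. Also, $P$ is a fixed polynomial in the functions $\operatorname{sgn}(x_j-x_i)$. Hence $P$ is a linear combination of products $g_1(x_1)\cdots g_h(x_h)$ with $|g_b|=1$, whose coefficients have total modulus $(\log n)^{O(1)}$.

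For one such product, the weighted sum over the tuples has modulus $|A(G^1,G^2,G^3)|$, where $G^b_i=g_b(b,i,1)-g_b(b,i,-1)$. These entries have modulus at most $2$. Separating real and imaginary parts bounds the sum by $64\|A\|$, which proves the claim. ∎

## 6 Discussion and Open Problems

Under Gap-ETH, the best polynomial-time factor for the gain of Maximum Acyclic Subgraph, and of every non-trivial pairwise ordering CSP, has order $\log n$. For the excess over (1), the algorithm of [CMM07] matches our lower bound whenever the excess is at least a large constant times $n\log n$. We have not proved a matching upper bound for smaller excess.

Our reduction takes superpolynomial time, because each scale of the ordering costs $O(\log(2s/t))$ bits in the name of a vertex. Is approximating the gain within $c\log n$ NP-hard for some $c>0$?

Our proof also gives no constant lower bound on the gain as a fraction of $m$. Is the logarithmic loss unavoidable in digraphs that have an acyclic subgraph with $0.99m$ arcs?
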